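\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corol}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\Bin}{\operatorname{Bin}}

\begin{document}

\title{\bf Adaptive Testing for Uniformity at the Instance-optimal Sample Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper asks whether one test of uniformity on $N$ categories can compete, at every alternative $p$, with the best test that knows $p$ up to a relabeling of the categories. Blanc, Canonne and Waingarten matched the sample size $\opt(p)$ of that oracle up to a polylogarithmic factor. We reduce the factor to a universal constant, and we determine $\opt(p)$ up to constants by an explicit formula in the $\ell_j$ norms of the deviation from uniformity. The test sums the $k$ largest squared residuals, selects $k$ from the data, and is calibrated by simulation. Two consequences follow. The optimal competitive ratio for sequential uniformity tracking is of order $\log\log\opt(p)$. The minimax separation rate in $\ell_r$ is obtained for every $2<r<\infty$, and it has a third regime when $r$ is not an integer.
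\end{abstract}

\section{Introduction}\label{sec:intro}

Testing whether categorical data are uniformly distributed is one of the oldest problems in statistics and a basic problem in distribution testing. Suppose that $T$ independent observations are drawn from a distribution $p=(p_1,\dots,p_N)$ on $N\geq2$ categories, and let $u=(1/N,\dots,1/N)$. We consider
\[
H_0:p=u\quad\text{versus}\quad H_a:p\neq u,
\]
with no restriction on the relative sizes of $N$ and $T$. Against alternatives at total variation distance $\epsilon$, the minimax sample size is of order $\sqrt N/\epsilon^2$ \citep{Pan08,VV17}, and it is attained by counting collisions \citep{DGPP19}. Other distances were studied by \citet{Wag15}, \citet{CC22} and \citet{KCG24}. Sparse alternatives were studied by \citet{AW15} and \citet{BM24}.

Each of the above results fixes a class of alternatives and describes its hardest member. A given alternative can be much easier to detect than its distance from $u$ suggests. For this reason, \citet{BCW25} proposed a benchmark for each alternative separately. For a permutation $\pi$ of the categories, let $p^\pi$ be the relabeled distribution. Define $\opt(p)$ as the least $T$ for which some test $\varphi$, possibly randomized, satisfies
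\[
\E_u\varphi\leq0.1\quad\text{and}\quad\E_{p^\pi}\varphi\geq0.9\quad\text{for all }\pi.
\]
This oracle test may depend on $p$. Without knowledge of $p$, \citet{BCW25} detect every alternative with $\opt(p)\cdot\operatorname{polylog}\opt(p)$ observations. They do so both for a fixed sample size and in a sequential version that they call tracking. To our knowledge this is the best guarantee to date, and the optimal factor has remained open in both versions.

This paper determines both factors. We construct a single test that
\begin{enumerate}
\item has level $\alpha$ for all $N$ and $T$;
\item has power at least $0.9$ against every $p\neq u$ as soon as $T\geq C(\alpha)\opt(p)$.
\end{enumerate}
We also show that $\opt(p)$ is within universal constant factors of
\begin{equation}\label{Tstar}
T^*(p)=\min_{j\geq2}\;j\cdot\max\left\{\frac{1}{|p-u|_j},\ \frac{N^{1/j-1}}{|p-u|_j^2}\right\},
\end{equation}
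where the minimum is over integers. For tracking, the optimal factor is of order $\log\log\opt(p)$.

Our construction starts from the test that \citet{XZ23} developed for alphas in factor pricing models. They maximize a quadratic form over subsets of size $k$ and replace its matrix by a diagonal one, so that the statistic becomes a sum of the $k$ largest squares. They then choose $k$ by maximizing a standardized statistic and calibrate the result by simulation. Related adaptive tests go back to \citet{Fan96} and \citet{DJ04}.

The feature of their statistic that matters here is convexity. The deviations $p_i-1/N$ sum to zero, so the change in the mean of a convex symmetric sum is a sum of nonnegative terms, one for each category. We can therefore isolate the categories that carry the signal, and the others cannot cancel their contribution. Convexity was used by \citet{DGPP18} for the different purpose of identifying worst-case alternatives. Our lower bound expands Poisson laws in Charlier polynomials, in the tradition of the moment methods of \citet{Val11} and \citet{WY20}. It handles the random relabeling by the symmetric polynomial technique of \citet{HN24}.

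Section~\ref{sec:meth} constructs the test, and Section~\ref{sec:theory} establishes its size, power and optimality. Section~\ref{sec:app} gives examples and treats $\ell_r$ separation and tracking. All proofs are in the Appendix.

We close with some notation. For $z\in\mathbb R^N$, write $|z|_j=(\sum_i|z_i|^j)^{1/j}$, and let $x_+=\max(x,0)$. Let $Y_i$ be the number of observations in category $i$, and put
\[
\mu=T/N,\qquad d=p-u,\qquad\Delta=Td,
\]
so that $\E_pY_i=\mu+\Delta_i$. Unless an argument is displayed, $c$ and $C$ are positive universal constants that may change from line to line. We write $x\asymp y$ when $cy\leq x\leq Cy$.

\section{Methodology}\label{sec:meth}

\subsection{Test statistics}
Suppose first that the departure from uniformity is carried by an unknown set $S$ of $k<N$ categories. Under $H_0$, the subvector $(Y_i)_{i\in S}$ has inverse covariance matrix $\mu^{-1}\{I+\mathbf 1\mathbf 1^\top/(N-k)\}$. Maximizing the corresponding quadratic form over $S$ gives
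\begin{equation}\label{full}
\frac1\mu\max_{|S|=k}\left[\sum_{i\in S}(Y_i-\mu)^2+\frac1{N-k}\Big\{\sum_{i\in S}(Y_i-\mu)\Big\}^2\right].
\end{equation}

\subsection{Modified tests}
In the spirit of \citet{XZ23}, we keep only the identity part of the matrix in (\ref{full}). Dropping the factor $1/\mu$, we obtain
\[
G_T(k)=\max_{|S|=k}\sum_{i\in S}(Y_i-\mu)^2,\qquad0\leq k\leq N.
\]
A single sort yields all these statistics. The case $k=1$ is the maximum test, and $k=N$ is Pearson's test.

\subsection{Selection of $k$ and adaptive testing}
We select $k$ by charging a price $b^2$ for each category included. For $b\geq0$, let $f_b(y)=\{(y-\mu)^2-b^2\}_+$ and
\begin{equation}\label{dual}
S_T(b)=\max_{0\leq k\leq N}\{G_T(k)-kb^2\}=\sum_{i=1}^Nf_b(Y_i).
\end{equation}
Let $m_b$ and $v_b$ be the mean and variance of $S_T(b)$ under $H_0$. Both are finite sums that involve only the law of $(Y_1,Y_2)$. We use two families of thresholds $b$, each threshold having a weight $w$:
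\begin{align*}
\text{(I)}\quad&(b,w)=(l\sqrt\mu,\ l+1),\quad l=0,1,2,\dots;\\
\text{(II)}\quad&(b,w)=(l-\mu,\ l+1),\quad l\text{ an integer with }l\geq\mu.
\end{align*}
Family (I) is suited to counts that are nearly Gaussian, and family (II) to small counts. Let $\mathcal B$ consist of the pairs with $v_b>0$. It is finite, because $f_b(Y_i)=0$ for $b\geq T$. The adaptive statistic is
\[
\mathcal G_T=\max_{(b,w)\in\mathcal B}\frac{S_T(b)-m_b}{w\sqrt{v_b}}
=\max_{0\leq k\leq N}\ \max_{(b,w)\in\mathcal B}\frac{G_T(k)-kb^2-m_b}{w\sqrt{v_b}},
\]
with $\mathcal G_T=0$ if $\mathcal B$ is empty.

\subsection{A simulation-based approach}
The null hypothesis is simple, so the usual Monte Carlo calibration applies. Fix $\alpha\in(0,1)$ and any integer $B$ with $\alpha(B+1)\geq2$.
\begin{enumerate}
\item Draw $B$ samples of size $T$ from $u$, independently of each other and of the data.
\item Compute the statistics $\mathcal G^*_{T,1},\dots,\mathcal G^*_{T,B}$ from these samples.
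\item Reject $H_0$ if $1+\#\{s:\mathcal G^*_{T,s}\geq\mathcal G_T\}\leq\alpha(B+1)$.
\end{enumerate}
We call this the adaptive test.

\section{Theory}\label{sec:theory}

\subsection{Size under the null}
\begin{proposition}\label{prop:size}
For all $N\geq2$ and $T\geq1$, the adaptive test has level $\alpha$. Moreover, $P_u(\mathcal G_T>x)\leq4/x^2$ for every $x>0$.
\end{proposition}

The second statement shows that the search over $k$ has a bounded cost on the scale of $\mathcal G_T$.

\subsection{Power analysis}
For integers $j\geq2$, define
\begin{equation}\label{signal}
B_j=\max\big\{j,\ N^{1/(2j)}\sqrt{j\mu}\big\},\qquad R_T(p)=\max_{j\geq2}\frac{|\Delta|_j}{B_j}.
\end{equation}
The maximum is attained because $B_j\to\infty$. The next two theorems show that $R_T(p)$ governs both the power of our test and the power of all other tests.

\begin{theorem}\label{theo1}
For all $\alpha,\eta\in(0,1)$ there is a constant $K(\alpha,\eta)$ with the following property. For every $N\geq2$, $T\geq1$ and $p$ with $R_T(p)\geq K(\alpha,\eta)$, the adaptive test rejects with probability at least $1-\eta$.
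\end{theorem}

\begin{theorem}\label{theo2}
For every $N\geq2$, $T\geq1$ and $p$, every test $\varphi$ based on $T$ observations satisfies
\[
\frac1{N!}\sum_\pi\E_{p^\pi}\varphi\leq\E_u\varphi+CR_T(p).
\]
\end{theorem}

The equation $R_T(p)=1$ is solved by $T=T^*(p)$. This leads to our main conclusion.

\begin{corol}\label{cor1}
For every $N\geq2$ and $p\neq u$,
\[
cT^*(p)\leq\opt(p)\leq CT^*(p).
\]
The adaptive test has power at least $1-\eta$ against $p$ whenever $T\geq C(\alpha,\eta)\opt(p)$.
\end{corol}

\begin{remark}
Let $\mathcal P$ be any class of alternatives that is invariant under relabeling. By Corollary~\ref{cor1}, its minimax sample size is of order $\sup_{p\in\mathcal P}T^*(p)$. The same test attains this order for all such classes at once. We have not optimized the constants.
\end{remark}

\section{Examples and applications}\label{sec:app}

\subsection{Comparison with classical rates}
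The term $j=2$ in (\ref{Tstar}) is the familiar guarantee for the collision test. Terms with $j$ of order $\log N$ reflect the largest deviation. Table~\ref{tab1} evaluates (\ref{Tstar}) at three alternatives. In the last row, the term $j=2$ is of order $N^{3/4}$, and every term with $j\geq4$ is at least of order $N^{11/16}$. Hence an intermediate term can be smaller than both extremes by a power of $N$.

\begin{table}[h]
\centering
\caption{Order of $\opt(p)$ as $N\to\infty$. In the last two rows, the other categories share the remaining mass equally.}\label{tab1}
\smallskip
\begin{tabular}{lcc}
\toprule
Alternative & Best $j$ & $\opt(p)$\\
\midrule
$d_i=\pm\epsilon/N$ for all $i$ & $2$ & $\sqrt N/\epsilon^2$\\
$p_1=2/N$ & $\asymp\log N$ & $N\log N$\\
$d_i=N^{-3/4}$ for $i\leq N^{1/4}$ & $3$ & $N^{2/3}$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Separation in $\ell_r$}
Let $\epsilon_r(N,T)$ be the infimum of those $\epsilon$ for which some test of level $0.1$ has power at least $0.9$ whenever $|p-u|_r\geq\epsilon$. \citet{Wag15} settled the cases $1\leq r\leq2$ and $r=\infty$, and left a gap for $2<r<\infty$. Put $a=\lfloor r\rfloor$ and
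\[
\psi_r(N,T)=\begin{cases}
T^{-1},&T\leq N^{1-1/a},\\[2pt]
T^{-1}\big(N^{1-a}T^a\big)^{(a+1-r)/(2r)},&N^{1-1/a}<T\leq N^{1-1/(a+1)},\\[2pt]
N^{1/(2r)}(NT)^{-1/2},&T>N^{1-1/(a+1)}.
\end{cases}
\]

\begin{theorem}\label{theo3}
For $2\leq r<\infty$, $N\geq2$ and $T\geq1$,
\[
c\,\psi_r(N,T)\leq\epsilon_r(N,T)\leq Cr\,\psi_r(N,T).
\]
The adaptive test attains the upper bound for every $r$.
\end{theorem}

The last two regimes coincide when $r$ is an integer. For other $r$, the rate has two phase transitions.

\subsection{Sequential tracking}
Now let the observations arrive one at a time. Fix $\delta\in(0,1/4]$. A \emph{tracker} is a possibly randomized stopping time $\tau$, the time at which $H_0$ is rejected, such that $P_u(\tau<\infty)\leq\delta$.

\begin{theorem}\label{theo4}
(a) For every $N\geq2$ there is a tracker such that, for all $p\neq u$,
\[
\E_p\tau\leq C\opt(p)\,\log\big[\delta^{-1}\log\{e\opt(p)\}\big].
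\]
(b) For every $N\geq2$ and every tracker, there is a sequence of alternatives along which $\opt(p)\to\infty$ and
\[
\E_p\tau\geq\frac{c}{\log N}\,\opt(p)\log\log\opt(p).
\]
\end{theorem}

\begin{remark}
For fixed $\delta$, Theorem~\ref{theo4} shows that the optimal competitive ratio, as a function of $\opt(p)$, has order $\log\log\opt(p)$. This holds uniformly over $N$, and also for each fixed $N$. We do not determine the joint dependence on $N$ and $\opt(p)$. Part (b) rests on the iterated logarithm phenomenon found by \citet{Far64}, and we include a short proof.
\end{remark}

\appendix

\section{Proofs of Proposition~\ref{prop:size} and Theorem~\ref{theo1}}

\begin{proof}[Proof of Proposition~\ref{prop:size}]
Under $H_0$, the statistics $\mathcal G_T,\mathcal G^*_{T,1},\dots,\mathcal G^*_{T,B}$ are exchangeable, which gives the level. By Chebyshev's inequality,
\[
P_u(\mathcal G_T>x)\leq x^{-2}\sum_{(b,w)\in\mathcal B}w^{-2}\leq\frac{\pi^2}{3x^2}.\qedhere
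\]
\end{proof}

\subsection{A power criterion for one threshold}
Let $T\geq2$. Fix $b\geq0$ and write $f=f_b$ and $\rho=b+\sqrt{\mu+1}$. Split $f=f^++f^-$, where $f^+(y)=f(y)\mathbf 1\{y>\mu\}$ is nondecreasing and $f^-(y)=f(y)\mathbf 1\{y<\mu\}$ is nonincreasing.

For $0\leq t\leq T$, put $F(t)=\E f\{\Bin(T,t/T)\}$. With $\nabla^2f(y)=f(y+2)-2f(y+1)+f(y)$, differentiation gives
\begin{equation}\label{second}
F''(t)=(1-1/T)\,\E\nabla^2f\{\Bin(T-2,t/T)\}\geq0,
\end{equation}
since $f$ is convex. Define
\[
D(z)=F(\mu+z)-F(\mu)-F'(\mu)z\geq0.
\]
Because $\sum_i\Delta_i=0$, the change in the mean of the statistic is
\begin{equation}\label{gain}
M_b:=\E_pS_T(b)-m_b=\sum_{i=1}^ND(\Delta_i).
\end{equation}

\begin{lemma}\label{lem:cell}
Let $Y$ be binomial with $T$ trials and mean $\lambda=\mu+z$.
\begin{itemize}
\item[(a)] $\E f(Y)^2\leq C(z^2+\rho^2)\E f(Y)$.
\item[(b)] If $|z|\geq8\rho$, then $D(z)\geq z^2/4$.
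\item[(c)] If $|z|\geq H\rho$ with $H\geq8$, then $\var f^\pm(Y)\leq Cz^4/H$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Couple $Y'\sim\Bin(T-1,\lambda/T)$ so that $Y'\leq Y$. For every function $h$, we have $\E\{Yh(Y)\}=\lambda\E h(Y'+1)$.

For the upper tail, take $V=(Y-\mu-b)_+$ and the nondecreasing function $g(y)=(y-\mu-b)_+^3$. Then $\E\{Yg(Y-1)\}=\lambda\E g(Y')\leq\lambda\E g(Y)$, and so
\[
\E\{(Y-\lambda)g(Y)\}\leq\E[Y\{g(Y)-g(Y-1)\}]\leq3\E(YV^2).
\]
On $\{V>0\}$ we have $Y=V+\mu+b$ and $Y-\lambda\geq V-|z|$. Hence
\[
\E V^4\leq(|z|+3)\E V^3+3(\mu+b)\E V^2.
\]
The inequality $sV^3\leq(V^4+s^2V^2)/2$ now gives $\E V^4\leq\{(|z|+3)^2+6(\mu+b)\}\E V^2$.

For the lower tail, take $V=(\mu-b-Y)_+$ and the nonincreasing function $g(y)=(\mu-b-y)_+^3$. Then $\E\{Yg(Y)\}\geq\lambda\E g(Y+1)$, and so
\[
\E\{(\lambda-Y)g(Y)\}\leq\lambda\E\{g(Y)-g(Y+1)\}\leq3\lambda\E V^2.
\]
On $\{V>0\}$ we have $\lambda-Y\geq V-|z|$. The same argument gives $\E V^4\leq(z^2+6\lambda)\E V^2$.

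In both cases $\E V^4\leq C(z^2+\rho^2)\E V^2$ and $f^\pm(Y)=V(V+2b)$. Thus $V^2\leq f^\pm(Y)$ and $f^\pm(Y)^2\leq2V^4+8b^2V^2$. Since $f^2=(f^+)^2+(f^-)^2$, part (a) follows.

(b) Convexity and $F(\mu)\geq0$ give $F(\mu)+F'(\mu)z\leq2F(\mu+z/2)$. Also $F(\mu+z)\geq z^2-b^2$ and $F(\mu+z/2)\leq z^2/4+\mu+|z|/2$. Therefore
\[
D(z)\geq z^2/2-b^2-2\mu-|z|\geq z^2(1/2-1/32-1/8)\geq z^2/4.
\]

(c) We have $|f^\pm(Y)-f^\pm(\lambda)|\leq|Y-\lambda|(2|z|+|Y-\lambda|)$. The second and fourth central moments of $Y$ are at most $\lambda$ and $3\lambda^2+\lambda$. Hence $\var f^\pm(Y)\leq8z^2\lambda+2(3\lambda^2+\lambda)$. It remains to note that $|z|\geq8$ and $\lambda\leq\rho^2+|z|\leq2z^2/H$.
\end{proof}

\begin{lemma}\label{lem:power}
For $x>0$ and $\eta\in(0,1)$ there is a constant $\kappa(x,\eta)$ with the following property. If a pair $(b,w)$ in family (I) or (II) satisfies
\begin{equation}\label{criterion}
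M_b\geq\kappa\,\rho\,(w\sqrt{m_b}+\rho),
\end{equation}
then $P_p(\mathcal G_T\leq x)\leq\eta$.
\end{lemma}

\begin{proof}
As $M_b>0$, the statistic $S_T(b)$ is not constant. Every count vector has positive probability under $u$, so $v_b>0$ and $(b,w)\in\mathcal B$.

Multinomial counts are negatively associated \citep{JP83}. In particular, $h(Y_i)$ and $h(Y_k)$ have nonpositive covariance for monotone $h$ and $i\neq k$. Hence
\[
\var_pS_T(b)\leq2\sum_i\{\var_pf^+(Y_i)+\var_pf^-(Y_i)\}.
\]
Under $u$, Lemma~\ref{lem:cell}(a) gives $v_b\leq C\rho^2m_b$.

Under $p$, fix $H\geq8$. Apply Lemma~\ref{lem:cell}(a) to the categories with $|\Delta_i|<H\rho$, and Lemma~\ref{lem:cell}(c) to the others. By Lemma~\ref{lem:cell}(b) and (\ref{gain}), the latter satisfy $\sum\Delta_i^4\leq(\sum\Delta_i^2)^2\leq16M_b^2$. Thus
\[
\var_pS_T(b)\leq CH^2\rho^2(m_b+M_b)+CM_b^2/H.
\]
For large $\kappa$, condition (\ref{criterion}) implies $xw\sqrt{v_b}\leq M_b/2$. Chebyshev's inequality then yields
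\[
P_p(\mathcal G_T\leq x)\leq\frac{4\var_pS_T(b)}{M_b^2}\leq C\Big(\frac{H^2}{\kappa^2}+\frac{H^2}{\kappa}+\frac1H\Big).
\]
Choose first $H$ and then $\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo1}}
Suppose that $\mathcal G_T>x$ and the test does not reject. Then more than $\alpha(B+1)/2$ of the simulated statistics exceed $x$. By Proposition~\ref{prop:size} and Markov's inequality, this has probability at most $8/(\alpha x^2)$. In view of Lemma~\ref{lem:power}, it suffices to show that, for each $\kappa$, some pair satisfies (\ref{criterion}) once $R=R_T(p)$ exceeds a constant that depends only on $\kappa$.

Let $j$ attain the maximum in (\ref{signal}). Then
\begin{equation}\label{max}
|\Delta|_j=RB_j,\qquad|\Delta|_i\leq RB_i\quad\text{for all }i\geq2.
\end{equation}
Since $Rj\leq|\Delta|_j\leq|\Delta|_1\leq2T$, we have $T\geq2j$ when $R\geq4$.

\medskip\noindent\emph{Step 1: the case $j=2$.}
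Here $B_2^2=\max(4,2\sqrt N\mu)$. If $\mu>1$, take $(b,w)=(0,1)$. Then $\nabla^2f=2$, $m_b\leq N\mu$ and $\rho\leq\sqrt{2\mu}$.

If $\mu\leq1$, take $(b,w)=(1-\mu,2)$. On the nonnegative integers, $f(y)$ equals $(y-\mu)^2-b^2$ for $y\geq1$ and is at least that value for $y=0$. So $\nabla^2f\geq2$. Moreover, $f(0)=(2\mu-1)_+\leq\mu^2$ and $f(y)\leq\frac32y(y-1)$ for $y\geq1$. Hence $m_b\leq3N\mu^2$ and $\rho\leq3$.

In both cases, (\ref{second}) gives $F''\geq1$, so $M_b\geq|\Delta|_2^2/2=R^2B_2^2/2$. Also $\rho(w\sqrt{m_b}+\rho)\leq CB_2^2$. Thus (\ref{criterion}) holds for large $R$.

\medskip\noindent\emph{Step 2: locating the signal when $j\geq3$.}
Put
\[
\sigma=\max(j,\sqrt{j\mu}),\qquad\nu=\min(1,\mu/j),\qquad Q=(B_j/\sigma)^j.
\]
Then $Q\geq1$, $Q^2\geq N\nu^j$, $\sigma^2\geq\mu+1$, and $|\Delta|_j^j=(R\sigma)^jQ$.

The definition of $B_j$ gives $B_{2j}^2\leq4B_j\sigma$. By (\ref{max}),
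\[
\sum_{|\Delta_i|>8R\sigma}|\Delta_i|^j\leq(8R\sigma)^{-j}(RB_{2j})^{2j}\leq2^{-j}|\Delta|_j^j\leq\tfrac18|\Delta|_j^j.
\]
Next, $4(j\mu)^{(j-2)/2}\leq\frac49B_j^j$ and $2\sqrt N\mu(j\mu)^{(j-2)/2}\leq\frac23B_j^j$. By (\ref{max}) again,
\[
\sum_{|\Delta_i|\leq R\sqrt{j\mu}/4}|\Delta_i|^j\leq(R\sqrt{j\mu}/4)^{j-2}R^2B_2^2\leq\tfrac16|\Delta|_j^j.
\]
The remaining categories carry more than half of $|\Delta|_j^j$. Hence one of the sets
\[
I_1=\{i:\sqrt R\,\sigma<|\Delta_i|\leq8R\sigma\},\qquad
I_2=\{i:R\sqrt{j\mu}/4<|\Delta_i|\leq\sqrt R\,\sigma\}
\]
satisfies
\begin{equation}\label{quarter}
\sum_{i\in I}|\Delta_i|^j\geq\tfrac14(R\sigma)^jQ.
\end{equation}

\medskip\noindent\emph{Step 3: the case where (\ref{quarter}) holds for $I_1$.}
Let $L=R^{1/4}$, and assume $L\geq24$. If $\mu\geq j$, use family (I) with $l=\lceil L\sqrt j\rceil$. If $\mu<j$, use family (II) with $l=\lceil\mu+Lj\rceil$. In both cases,
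\[
L\sigma\leq b\leq2L\sigma,\qquad\rho\leq3L\sigma,\qquad w\leq3Lj.
\]
Every $i\in I_1$ has $|\Delta_i|>L^2\sigma\geq8\rho$. The set $I_1$ is nonempty, and (\ref{quarter}) gives $\sum_{I_1}\Delta_i^2\geq(8R\sigma)^{2-j}(R\sigma)^jQ/4$. Lemma~\ref{lem:cell}(b) and (\ref{gain}) therefore imply
\begin{equation}\label{gainA}
M_b\geq\max\big\{L^4\sigma^2/4,\ 8^{-j}\sigma^2Q\big\}.
\end{equation}

We now bound $m_b$. For $\theta>0$ and $y>b$, we have $y^2\leq3\theta^{-2}e^{\theta y/2}\leq3\theta^{-2}e^{\theta y-\theta b/2}$. Also $\E_ue^{\pm\theta(Y_1-\mu)}\leq\exp\{\mu(e^\theta-1-\theta)\}$. It follows that
\[
m_b\leq6N\theta^{-2}\exp\{\mu(e^\theta-1-\theta)-\theta b/2\}.
\]
If $\mu\geq j$, take $\theta=\sqrt{j/\mu}$. Then $\mu(e^\theta-1-\theta)\leq j$ and $\theta b\geq Lj$. If $\mu<j$, take $\theta=1+\log(1/\nu)$. Then $\mu e^\theta=ej$ and $\theta b/2\geq Lj/2+j\log(1/\nu)$. In both cases $\theta^{-2}\leq\sigma^2$, and
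\[
m_b\leq6\sigma^2N\nu^je^{3j-Lj/2}\leq6\sigma^2Q^2e^{3j-Lj/2}.
\]
Together with (\ref{gainA}), this gives
\[
\frac{\rho(w\sqrt{m_b}+\rho)}{M_b}\leq CL^2j\,8^je^{3j/2-Lj/4}+\frac{36}{L^2}.
\]
The right side tends to zero as $L\to\infty$, uniformly in $j\geq3$.

\medskip\noindent\emph{Step 4: the case where (\ref{quarter}) holds for $I_2$.}
Let $A=\sqrt R$, and assume $A\geq8$. Since $I_2$ is nonempty, $\sqrt{j\mu}<\sigma/2$. Hence $\sigma=j$ and $\mu<j/4$. Use family (II) with $l=j-1$, so that $b=j-1-\mu\geq\mu$, $w=j$ and $\rho\leq2j$.

The function $f$ vanishes at $0,1,\dots,j-1$. For integers $y\geq j$, we have $f(y)\leq y^2\leq j^2\binom yj$. Therefore
\begin{equation}\label{nullB}
m_b\leq Nj^2\mu^j/j!\leq j^2e^jN\nu^j\leq j^2e^jQ^2.
\end{equation}

Moreover, $\nabla^2f(j-2)=f(j)=2b+1\geq1$. For $0\leq t\leq j\leq T/2$, formula (\ref{second}) gives
\[
F''(t)\geq\frac12\binom{T-2}{j-2}\Big(\frac tT\Big)^{j-2}\Big(1-\frac tT\Big)^{T-j}\geq\frac12\Big(\frac tj\Big)^{j-2}e^{-2j}.
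\]
Fix $i\in I_2$. Then $|\Delta_i|>R\mu/4>\mu$, and so $\Delta_i>0$. The interval $[\Delta_i/(2A),\Delta_i/A]$ lies in $[\mu,j]$, and $\mu+\Delta_i-t\geq\Delta_i/2$ on it. Restricting the integral below to this interval, we get
\[
D(\Delta_i)=\int_\mu^{\mu+\Delta_i}(\mu+\Delta_i-t)F''(t)\,dt
\geq\frac{\Delta_i^2}{8A}\Big(\frac{\Delta_i}{2Aj}\Big)^{j-2}e^{-2j}
\geq\Big(\frac{\Delta_i}{2e^2Aj}\Big)^j.
\]
By (\ref{gain}) and (\ref{quarter}), $M_b\geq\frac14Q\{A/(2e^2)\}^j$. With (\ref{nullB}), this yields
\[
\frac{\rho(w\sqrt{m_b}+\rho)}{M_b}\leq Cj^3e^{j/2}\Big(\frac{2e^2}{A}\Big)^j.
\]
The right side tends to zero as $A\to\infty$, uniformly in $j\geq3$. This completes the proof.\qed

\section{Proof of Theorem~\ref{theo2}}

The first lemma bounds the effect of a random relabeling. It follows the approach of \citet{HN24}. We need it for signed densities, so we give the proof.

\begin{lemma}\label{lem:perm}
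Let $\omega$ be a probability measure, and let $g_1,\dots,g_N\in L^2(\omega)$ be real functions with mean zero. Put
\[
\Lambda(y)=\frac1{N!}\sum_\pi\prod_{k=1}^N\{1+g_{\pi(k)}(y_k)\},\qquad
a=\frac1N\Big\|\sum_ig_i\Big\|^2,\qquad v=\frac1N\sum_i\|g_i\|^2,
\]
where the norms are those of $L^2(\omega)$. Then $\int(\Lambda-1)^2d\omega^{\otimes N}\leq\sum_{r=1}^Ne^{3r}(a^r+v^r)$.
\end{lemma}

\begin{proof}
Let $A_{ik}=\langle g_i,g_k\rangle$. Let $\xi$ be a circularly symmetric complex Gaussian vector with $\E\xi_i\bar\xi_k=A_{ik}$. Wick's formula states that, for $|S|=|S'|$, the mean of $\prod_{i\in S}\xi_i\prod_{k\in S'}\bar\xi_k$ is the permanent of $A_{S,S'}$. With $e_r$ the elementary symmetric polynomial of degree $r$, we obtain
\[
\int\Lambda^2d\omega^{\otimes N}=\frac1{N!}\sum_\pi\prod_i(1+A_{i\pi(i)})
=1+\sum_{r=1}^N\frac{\E|e_r(\xi)|^2}{r!\binom Nr}.
\]
Put $U=|\sum_i\xi_i|$ and $W=\sum_i|\xi_i|^2$. For complex $z$, we have $|1+z|\leq\exp(\operatorname{Re}z+|z|^2/2)$. Cauchy's estimate for $z\mapsto\prod_i(1+z\xi_i)$ on the circle of radius $s$ gives
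\[
|e_r(\xi)|\leq s^{-r}\exp(sU+s^2W/2).
\]
Choosing $1/s=\max(U/r,\sqrt{W/r})$, we find $|e_r(\xi)|^2\leq e^{3r}\{(U/r)^{2r}+(W/r)^r\}$.

Now $\E U^{2r}=r!(Na)^r$, and Minkowski's inequality gives $\E W^r\leq r!(Nv)^r$. Since $\binom Nr\geq(N/r)^r$, the $r$th term of the sum is at most $e^{3r}(a^r+v^r)$. Finally, $\Lambda$ has mean one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}]
Put $\varepsilon=4R_T(p)$. We may assume that $\varepsilon$ is smaller than a suitable universal constant, since otherwise the claim holds with a large $C$.

\medskip\noindent\emph{Step 1: Poisson sampling.}
Draw a Poisson number of observations with mean $4T$. By Chebyshev's inequality, at least $T$ are available with probability at least $1/2$. Apply $\varphi$ to the first $T$ in that case, and accept otherwise. The counts are sufficient, and they are independent Poisson variables. Hence
\begin{equation}\label{tv}
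\frac1{N!}\sum_\pi\E_{p^\pi}\varphi-\E_u\varphi\leq\|\bar P-P_0\|_1.
\end{equation}
Here $P_0$ is the law of the counts under $u$, $\bar P$ is their law under $p^\pi$ averaged over $\pi$, and $\|\cdot\|_1$ is the $\ell_1$ norm on signed measures.

In the rest of this proof, $\mu$, $\Delta$ and $B_j$ are computed with $4T$ in place of $T$. This multiplies $\Delta$ by four and does not decrease $B_j$. So $|\Delta|_j\leq\varepsilon B_j$ for all $j\geq2$.

The sequence $N^{1/j}\mu/j$ is decreasing. Let $J$ be the largest $j\geq2$ at which it is at least one, and let $J=1$ if there is no such $j$. Then
\begin{equation}\label{moments}
|\Delta|_j^j\leq\varepsilon^j\sqrt N(j\mu)^{j/2}\quad(2\leq j\leq J),\qquad
|\Delta|_j^j\leq(\varepsilon j)^j\quad(j>J).
\end{equation}

\medskip\noindent\emph{Step 2: removing the terms of degree above $J$.}
Let $\omega_j$ be the signed measure on the nonnegative integers with generating function $e^{\mu(z-1)}(z-1)^j$. Then $\omega_0$ is the Poisson law with mean $\mu$, and $\|\omega_j\|_1\leq2^j$. The Poisson law with mean $\mu+\Delta_i$ is
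\[
P_i=\sum_{j\geq0}\frac{\Delta_i^j}{j!}\,\omega_j.
\]
Let $\widetilde P_i$ be this sum restricted to $j\leq J$. By (\ref{moments}) and $j!\geq(j/e)^j$,
\[
\sum_i\|\widetilde P_i-P_i\|_1\leq\sum_{j>J}\frac{2^j|\Delta|_j^j}{j!}\leq\sum_{j\geq2}(2e\varepsilon)^j\leq C\varepsilon^2.
\]
Let $\widetilde P$ be the average of $\bigotimes_k\widetilde P_{\pi(k)}$ over $\pi$. Expanding each product around $\bigotimes_kP_{\pi(k)}$ gives
\begin{equation}\label{trunc}
\|\widetilde P-\bar P\|_1\leq\prod_i(1+\|\widetilde P_i-P_i\|_1)-1\leq C\varepsilon^2.
\end{equation}

\medskip\noindent\emph{Step 3: the second moment.}
The functions $c_j=d\omega_j/d\omega_0$ are the Charlier polynomials. They are orthogonal in $L^2(\omega_0)$, with $c_0=1$ and $\|c_j\|^2=j!/\mu^j$. Apply Lemma~\ref{lem:perm} to $g_i=\sum_{j=1}^J\Delta_i^jc_j/j!$, for which $\Lambda=d\widetilde P/dP_0$. Since $\sum_i\Delta_i=0$, (\ref{moments}) gives
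\[
a=\sum_{j=2}^J\frac{(\sum_i\Delta_i^j)^2}{N\mu^jj!}\leq\sum_{j\geq2}(e\varepsilon^2)^j\leq C\varepsilon^4.
\]
We also have $\sum_i\Delta_i^{2j}\leq|\Delta|_j^{2j}$ and $N\mu=4T\geq4$. Hence
\[
v=\frac{|\Delta|_2^2}{N\mu}+\sum_{j=2}^J\frac{\sum_i\Delta_i^{2j}}{N\mu^jj!}
\leq\varepsilon^2\,\frac{\max(4,2\sqrt N\mu)}{N\mu}+C\varepsilon^4\leq C\varepsilon^2.
\]
Lemma~\ref{lem:perm} and the Cauchy--Schwarz inequality yield $\|\widetilde P-P_0\|_1\leq C\varepsilon$. Combining this with (\ref{tv}) and (\ref{trunc}) proves the theorem.
\end{proof}

\section{Proofs of Corollary~\ref{cor1} and Theorems~\ref{theo3} and~\ref{theo4}}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Write $s_j=j/|d|_j$ and $t_j=jN^{1/j-1}/|d|_j^2$. Then
\[
T^*(p)=\min_j\max(s_j,t_j),\qquad R_T(p)=\max_j\min\big\{T/s_j,\sqrt{T/t_j}\big\}.
\]
It follows that $R_T(p)\geq\sqrt{T/T^*(p)}$ when $T\geq T^*(p)$, and that $R_T(p)\leq\sqrt{T/T^*(p)}$ when $T\leq T^*(p)$.

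At $T=\opt(p)$, Theorem~\ref{theo2} gives $R_T(p)\geq c$. Hence $\opt(p)\geq cT^*(p)$. Theorem~\ref{theo1} then gives the claim about power. Finally, $T^*(p)$ is invariant under relabeling and is at least one. So Theorem~\ref{theo1} with $\alpha=\eta=0.1$ also gives $\opt(p)\leq CT^*(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo3}]
For integers $j\geq0$, put $q_j=\max(1,\sqrt N\mu^{j/2})$. For $j\geq1$, we have $q_j>1$ exactly when $T>N^{1-1/j}$. Therefore
\[
(T\psi_r)^r=q_a^{a+1-r}q_{a+1}^{r-a},\qquad q_j^{1/j}\leq B_j\leq jq_j^{1/j}\quad(j\geq2).
\]
H\"older's inequality gives
\[
|\Delta|_r^r\leq|\Delta|_a^{a(a+1-r)}|\Delta|_{a+1}^{(a+1)(r-a)}\leq\{(a+1)R_T(p)\,T\psi_r\}^r.
\]
Thus $R_T(p)\geq|d|_r/\{(a+1)\psi_r\}$, and Theorem~\ref{theo1} proves the upper bound.

For the lower bound, set $h=q_{a+1}/q_a$ and $k_0=q_a/h^a$. As $q_j^{1/j}$ is nonincreasing, $k_0\geq1$. As $\log q_j$ is convex in $j$, the line through its values at $a$ and $a+1$ lies below it at all integers. That is,
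\[
k_0h^j\leq q_j\qquad(j=0,1,2,\dots).
\]
In particular, $k_0\leq\sqrt N$ and $k_0h\leq\sqrt T$. So $k=\lfloor k_0\rfloor$ satisfies $k_0/2\leq k\leq N/2$.

For $0<\gamma\leq1/2$, let $\Delta_i=\gamma h$ for $i\leq k$, and $\Delta_i=-\gamma kh/(N-k)$ for $i>k$. These numbers sum to zero and are at least $-\mu$, so they define a distribution $p$. For $j\geq2$, we have $|\Delta|_j^j\leq2k(\gamma h)^j\leq2\gamma^jB_j^j$. Hence $R_T(p)\leq2\gamma$. On the other hand,
\[
|\Delta|_r^r\geq\gamma^rk_0h^r/2=(\gamma T\psi_r)^r/2.
\]
Take $\gamma$ to be a small universal constant. By Theorem~\ref{theo2}, no test of level $0.1$ has power $0.9$ against all relabelings of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo4}]
(a) At stage $s=1,2,\dots$, draw $n_s=\lceil4\log(8s^2/\delta)\rceil$ fresh samples of size $2^s$. Apply the adaptive test with $\alpha=0.1$ to each sample, and stop if more than half of these tests reject. By Hoeffding's inequality, stage $s$ stops under $u$ with probability at most $e^{-0.32n_s}\leq\delta/(8s^2)$. These bounds sum to less than $\delta$.

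Let $s_0\geq1$ be the least integer with $2^{s_0}\geq C(0.1,0.1)\opt(p)$, where the constant is that of Corollary~\ref{cor1}. Under $p$, each stage $s\geq s_0$ fails to stop with probability at most $1/8$. Hence
\[
\E_p\tau\leq\sum_{s\geq1}2^sn_s\,8^{-(s-s_0)_+}\leq C2^{s_0}n_{s_0},
\]
which is the stated bound.

(b) For $0<\theta\leq1/N$, let $p_\theta$ be the mixture of $u$ and the point mass at category $1$, with weights $1-\theta$ and $\theta$. Put $I=N\theta^2$ and $L=\log\log(1/\theta)$. The chi-square divergence of $p_\theta$ from $u$ is at most $I$, and $|p_\theta-u|_j\geq\theta/2$. Taking $j=\lceil\log N\rceil+1$ in (\ref{Tstar}) shows that $\opt(p_\theta)\leq C(\log N)/I$. Corollary~\ref{cor1} also gives $\opt(p_\theta)\to\infty$ as $\theta\to0$.

It therefore suffices to show that $\E_{p_\theta}\tau>L/(20I)$ for infinitely many of the values $\theta=e^{-k^2}$, $k=1,2,\dots$. Suppose instead that the opposite inequality holds for all large $k$. Define
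\[
t_k^-=\lfloor1/(50I)\rfloor,\qquad t_k^+=\lceil L/(2I)\rceil,\qquad E_k=\{t_k^-<\tau\leq t_k^+\}.
\]
Markov's inequality gives $P_{p_\theta}(\tau>t_k^+)\leq0.1$. Pinsker's inequality gives $P_{p_\theta}(\tau\leq t_k^-)\leq\delta+0.1$. Hence $P_{p_\theta}(E_k)\geq1/2$.

The event $E_k$ depends only on the first $t_k^+$ observations and on the auxiliary randomization. By the Cauchy--Schwarz inequality and $L=2\log k$,
\[
\tfrac14\leq P_u(E_k)(1+I)^{t_k^+}\leq P_u(E_k)\,e^{1+L/2}=ek\,P_u(E_k).
\]
Thus $\sum_kP_u(E_k)=\infty$. But $t_k^+\leq t_{k+1}^-$ for all large $k$, so these events are eventually disjoint. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Arias-Castro and Wang(2015)]{AW15}
Arias-Castro, E. and Wang, M. (2015). The sparse Poisson means model. \emph{Electronic Journal of Statistics} 9, 2170--2201.

\bibitem[Bhattacharya and Mukherjee(2024)]{BM24}
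Bhattacharya, B. B. and Mukherjee, R. (2024). Sparse uniformity testing. \emph{IEEE Transactions on Information Theory} 70.

\bibitem[Blanc et~al.(2025)]{BCW25}
Blanc, G., Canonne, C. L. and Waingarten, E. (2025). Instance-optimal uniformity testing and tracking. \emph{IEEE Symposium on Foundations of Computer Science}.

\bibitem[Chhor and Carpentier(2022)]{CC22}
Chhor, J. and Carpentier, A. (2022). Sharp local minimax rates for goodness-of-fit testing in multivariate binomial and Poisson families and in multinomials. \emph{Mathematical Statistics and Learning} 5.

\bibitem[Diakonikolas et~al.(2018)]{DGPP18}
Diakonikolas, I., Gouleakis, T., Peebles, J. and Price, E. (2018). Sample-optimal identity testing with high probability. \emph{International Colloquium on Automata, Languages, and Programming}.

\bibitem[Diakonikolas et~al.(2019)]{DGPP19}
Diakonikolas, I., Gouleakis, T., Peebles, J. and Price, E. (2019). Collision-based testers are optimal for uniformity and closeness. \emph{Chicago Journal of Theoretical Computer Science}.

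\bibitem[Donoho and Jin(2004)]{DJ04}
Donoho, D. and Jin, J. (2004). Higher criticism for detecting sparse heterogeneous mixtures. \emph{Annals of Statistics} 32, 962--994.

\bibitem[Fan(1996)]{Fan96}
Fan, J. (1996). Test of significance based on wavelet thresholding and Neyman's truncation. \emph{Journal of the American Statistical Association} 91, 674--688.

\bibitem[Farrell(1964)]{Far64}
Farrell, R. H. (1964). Asymptotic behavior of expected sample size in certain one sided tests. \emph{Annals of Mathematical Statistics} 35, 36--72.

\bibitem[Han and Niles-Weed(2024)]{HN24}
Han, Y. and Niles-Weed, J. (2024). Approximate independence of permutation mixtures. Preprint.

\bibitem[Joag-Dev and Proschan(1983)]{JP83}
Joag-Dev, K. and Proschan, F. (1983). Negative association of random variables with applications. \emph{Annals of Statistics} 11, 286--295.

\bibitem[Kotekal et~al.(2024)]{KCG24}
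Kotekal, S., Chhor, J. and Gao, C. (2024). Locally sharp goodness-of-fit testing in sup norm for high-dimensional counts. Preprint.

\bibitem[Paninski(2008)]{Pan08}
Paninski, L. (2008). A coincidence-based test for uniformity given very sparsely sampled discrete data. \emph{IEEE Transactions on Information Theory} 54, 4750--4755.

\bibitem[Valiant and Valiant(2017)]{VV17}
Valiant, G. and Valiant, P. (2017). An automatic inequality prover and instance optimal identity testing. \emph{SIAM Journal on Computing} 46, 429--455.

\bibitem[Valiant(2011)]{Val11}
Valiant, P. (2011). Testing symmetric properties of distributions. \emph{SIAM Journal on Computing} 40, 1927--1968.

\bibitem[Waggoner(2015)]{Wag15}
Waggoner, B. (2015). $\ell_p$ testing and learning of discrete distributions. \emph{Innovations in Theoretical Computer Science}.

\bibitem[Wu and Yang(2020)]{WY20}
Wu, Y. and Yang, P. (2020). Polynomial methods in statistical inference: theory and practice. \emph{Foundations and Trends in Communications and Information Theory} 17.

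\bibitem[Xia and Zhang(2023)]{XZ23}
Xia, Q. and Zhang, X. (2023). Adaptive testing for alphas in high-dimensional factor pricing models. arXiv:2304.06585.

\end{thebibliography}

\end{document}
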